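\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\snc}{s_{\rm nc}}

\title[Bad reduction of semistable Jacobians]
{The minimal number of places of bad reduction of a semistable Jacobian of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a non-isotrivial semistable family of complex curves of genus $g\geq 30$ over $\PP^1$ has at least six fibers with non-compact Jacobian. The bound is attained for every such $g$. Over an elliptic curve the corresponding minimum is one for every $g\geq 9$.
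\end{abstract}

\maketitle

\section{Introduction and main results}

Let $f:S\to B$ be a non-isotrivial semistable fibration of genus $g\geq 2$ on a smooth complex projective surface. Thus the fibers are connected reduced nodal curves and contain no $(-1)$-curves. Two numbers measure the bad reduction of $f$:
$$s=\#\{\text{singular fibers}\},\qquad
\snc=\#\{\text{fibers with non-compact Jacobian}\}.$$
The second one counts the places of bad reduction of the Jacobian of the generic fiber. The other $s-\snc$ singular fibers are of compact type, i.e., all their nodes are separating.

Szpiro asked for the least possible value of $s$ when $B=\PP^1$. Beauville \cite{Bea81} proved that $s\geq 4$ and constructed families with six singular fibers. Tan \cite{Tan95} proved that $s\geq 5$, and he conjectured that $s\geq 6$ for large $g$. The closest results to this conjecture that we know are the following, where $F$ denotes a fiber.

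\begin{theorem}[\cite{TTZ05}, \cite{CMZ}]\label{oldS}
Let $B=\PP^1$ and $s=5$. Then $S$ is birationally ruled. Moreover, either $(K_S+F)^2=0$, or $S$ is rational and $g\leq 17$.
\end{theorem}

Less is known about $\snc$. A non-isotrivial semistable family of abelian varieties over $\PP^1$ has at least four bad fibers. Four occurs in every dimension, as one sees by taking fiber powers of a suitable elliptic surface. For Jacobians there is the following improvement.

\begin{theorem}[\cite{LTXZ16}]\label{oldNC}
If $B=\PP^1$ and $g\geq 5$, then $\snc\geq 5$.
\end{theorem}

Our main result determines the minimum of $\snc$ in large genus.

\begin{theorem}\label{main}
Let $f:S\to\PP^1$ be a non-isotrivial semistable fibration of genus $g\geq 30$. Then
$$\snc\geq 6.$$
For each $g\geq 30$ there is such a fibration with $\snc=s=6$.
\end{theorem}

Since $s\geq\snc$, this contains Tan's conjecture. A curve of genus at least two has semistable reduction if and only if its Jacobian does \cite{DM69}. So we may restate the inequality as follows.

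\begin{corollary}
Let $J$ be the Jacobian of a non-isotrivial curve of genus at least $30$ over $\mathbb C(t)$. If $J$ has semistable reduction everywhere, then it has bad reduction at six or more places.
\end{corollary}

The main difficulty is that a bound on $\snc$ says nothing, a priori, about the number of fibers of compact type. Each of them weakens the canonical class inequality, on which Theorem \ref{oldS} rests. We deal with them in \S2.

\begin{theorem}\label{ct}
Let $B=\PP^1$. If $\snc\leq 5$ and $s\geq 6$, then $g\leq 29$.
\end{theorem}

On a regular surface, we multiply the holomorphic forms coming from the two sides of a separating node. On an irregular ruled surface, we use the fact that the separating nodes give orthonormal classes in the N\'eron--Severi group.

There remains the case $(K_S+F)^2=0$ of Theorem \ref{oldS}, in which the fibers are double covers of a fixed curve. For it we use an equivariant form of the Milnor--Wood inequality, proved in \S3.

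\begin{theorem}\label{MW}
Let $f:S\to B$ be a semistable fibration of genus $g\geq2$, smooth outside a non-empty finite set $\Sigma\subset B$ with $2g(B)-2+|\Sigma|>0$. Let $\iota\neq{\rm id}$ be an involution of $S$ over $B$ which fixes a section $P$ pointwise. Then
$$-2P^2\leq 2g(B)-2+|\Sigma|.$$
\end{theorem}

The inequality of Theorem \ref{main} is deduced in \S4, and examples are given in \S5.

When $B$ is an elliptic curve, the Arakelov inequality
$$0<\deg f_*\omega_{S/B}\leq \frac g2\,\bigl(2g(B)-2+\snc\bigr)$$
(see \cite{VZ06}) gives $\snc\geq1$. Castorena, Mendes Lopes and Pirola \cite{CMP} showed that $s=1$ occurs. In \S5 we note that $\snc=s=1$ occurs over every elliptic curve and for every $g\geq 9$.

\begin{remark}
We do not claim that the number $30$ is optimal, and we do not determine the minimum of $\snc$ over $\PP^1$ for $5\leq g\leq 29$.
\end{remark}

\section{Proof of Theorem \ref{ct}}

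In this section $B=\PP^1$, $g\geq 5$ and $\snc\leq 5$. We fix a set $\Sigma\subset\PP^1$ of exactly five points such that all fibers outside $\Sigma$ have compact Jacobian. Write
$$K=K_S,\qquad \omega=K_{S/\PP^1}=K+2F,\qquad L=K+F,$$
and put $q=q(S)$, $r=g-q$. Let $\chi_f=\deg f_*\omega$, and let $e_f$ be the total number of nodes of the fibers. Then $\chi_f>0$ and
\begin{equation}\label{inv}
\omega^2=K^2+8(g-1)=L^2+4(g-1),\qquad 12\chi_f=\omega^2+e_f.
\end{equation}

A separating node $p$ splits its fiber as $A_p+A_p'$. Both parts are connected, and
$$A_pA'_p=1,\qquad A_p^2=-1,\qquad p_a(A_p)+p_a(A'_p)=g.$$
Both genera are positive, since the fibers contain no $(-1)$-curves. The smaller one is the \emph{type} of $p$. Among the nodes of the fibers \emph{outside} $\Sigma$, let $\delta'$ be the number of those of type $1$, and $\delta''$ the number of the others. Put $\delta=\delta'+\delta''$. The hypothesis $s\geq6$ implies $\delta>0$, but we do not assume this until the end of the section.

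\begin{lemma}\label{hodge}
We have $f_*\omega=\OO^{\oplus q}\oplus\OO(1)^{\oplus r}$. Hence $p_g(S)=0$ and $\chi_f=r$.
\end{lemma}

\begin{proof}
This is the argument of Viehweg and Zuo \cite{VZ06}. By Fujita's semipositivity theorem, $f_*\omega=\bigoplus\OO(a_i)$ with $a_i\geq0$. Since $q=h^1(f_*K)$, exactly $q$ of the $a_i$ are zero.

The monodromy on $H^1(F)$ is unipotent at the points of $\Sigma$ and trivial around all other fibers. So the Higgs field has poles only along $\Sigma$:
$$\theta:f_*\omega\longrightarrow R^1f_*\OO_S\otimes\Omega^1_{\PP^1}(\log\Sigma)=R^1f_*\OO_S\otimes\OO(3).$$
Every $\theta$-invariant subsheaf of $f_*\omega\oplus R^1f_*\OO_S$ has degree at most zero \cite{Sim90}. The invariant subsheaf generated by $\OO(a_i)$ is $\OO(a_i)$ or $\OO(a_i)\oplus\OO(a_i-3)$. Thus $a_i\leq1$.
\end{proof}

The next lemma combines the base change of Tan \cite{Tan95} with the treatment of elliptic tails by Lu and Zuo \cite{LZ19}.

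\begin{lemma}\label{upper}
We have
\begin{align}
4\omega^2&\leq 8(g-1)+12r+5\delta'+8\delta'',\label{U3}\\
(7g-16)\,\omega^2&\leq 8(g-1)(3g-4)+(16g-28)\,r.\label{UM}
\end{align}
If $\delta=0$, then
\begin{equation}\label{U5}
7\omega^2\leq 25(g-1)+9r.
\end{equation}
\end{lemma}

\begin{proof}
We use the following case of Miyaoka's theorem \cite{Miy84}. Let $T$ be a minimal surface of general type. Suppose that $T$ contains chains of $(-2)$-curves of lengths $m_j-1$ and smooth elliptic curves $C_k$, all mutually disjoint. Then
\begin{equation}\label{miy}
3c_2(T)-K_T^2\geq 3\sum_j\Bigl(m_j-\frac1{m_j}\Bigr)-\sum_kC_k^2.
\end{equation}

Let $e\in\{3,5\}$. There is a cyclic cover $B'\to\PP^1$ of degree $e$, totally ramified over $\Sigma$ and unramified elsewhere, and $2g(B')-2=3e-5>0$. Let $T$ be the minimal resolution of $S\times_{\PP^1}B'$. It is semistable over $B'$, hence minimal of general type, and
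$$3c_2(T)-K_T^2=3e\,e_f-e\,\omega^2+(2g-2)(3e-5).$$

A node $xy=t^m$ of the stable model of $f$ has \emph{thickness} $m$. It accounts for $m$ nodes on $S$ and a chain of $m-1$ curves. If it lies over $\Sigma$, it gives one node of thickness $em$ after base change. Otherwise it gives $e$ nodes of thickness $m$. The thicknesses after base change add up to $e\,e_f$.

Outside $\Sigma$, a node of type $1$ and thickness $1$ cuts off a smooth elliptic curve of self-intersection $-1$. These curves are disjoint from the $(-2)$-curves, and from each other because $g>2$. Apply \eqref{miy} to their preimages in $T$ and to all the chains, and divide by $e$. A stable node over $\Sigma$ contributes $3/(e^2m)$ to the resulting upper bound for $\omega^2$. A stable node outside $\Sigma$ contributes $2$ if it has type $1$ and $m=1$, and $3/m$ otherwise. Therefore
$$\omega^2\leq(2g-2)\Bigl(3-\frac5e\Bigr)+\frac3{e^2}(e_f-\delta)+2\delta'+3\delta''.$$
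Substitute $e_f=12r-\omega^2$. Then $e=3$ gives \eqref{U3}, and $e=5$ gives \eqref{U5}.

Let $\delta_0$ be the number of non-separating nodes, and $\delta_i$ the number of nodes of type $i$, in all fibers. Moriwaki's inequality \cite{Mor98} states that
$$(8g+4)\chi_f\geq g\delta_0+\sum_{1\leq i\leq g/2}4i(g-i)\delta_i.$$
With \eqref{inv} and $g\geq 5$ it yields
$$g\,\omega^2-4(g-1)r\geq(3g-4)\delta'+(7g-16)\delta''\geq\frac{3g-4}5\,(5\delta'+8\delta'').$$
Inserting this in \eqref{U3}, we get \eqref{UM}.
\end{proof}

We now bound $\omega^2$ from below, using the following remark. Let $E$ be an effective divisor whose components have negative self-intersection, and suppose that $KE<0$. Then $E$ contains a $(-1)$-curve, which cannot lie in a fiber of $f$. Hence
\begin{equation}\label{FE}
FE\geq1.
\end{equation}

\begin{lemma}[\cite{TTZ05}]\label{nonruled}
If $S$ is not birationally ruled, then $\omega^2\geq6g-6$.
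\end{lemma}

\begin{proof}
Write $K=K_0+E_1+\cdots+E_N$, where $K_0$ is the nef pull-back of the canonical class of the minimal model, and the $E_i$ are the total transforms of the exceptional curves. By \eqref{FE}, $2g-2=KF\geq N\geq-K^2$. Now use \eqref{inv}.
\end{proof}

\begin{lemma}\label{regular}
Assume that $q=0$. Then $L$ is nef, and the following statements hold.
\begin{enumerate}
\item[$(1)$] If $L^2>0$, then $\omega^2=5g-6+h^0(2K+F)$.
\item[$(2)$] If $L^2=0$, then $S$ has a fibration with rational fiber $\Phi$ such that $F\Phi=2$.
\item[$(3)$] If some fiber has a separating node, then $\omega^2\geq6g-7$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{hodge}, $f_*L=\OO^{\oplus g}$. So $|L|$ cuts out the complete canonical system on a smooth fiber, and has no horizontal fixed component. On a vertical curve $C$ we have $LC=KC\geq0$. Thus $L$ is nef.

(1) By the Kawamata--Viehweg vanishing theorem,
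$$h^0(K+L)=1+\tfrac12L(2L-F)=L^2-g+2.$$
Now use \eqref{inv}.

(2) Let $M$ be the moving part of $|L|$. Since $L$ and $M$ are nef and $L^2=0$, we have $LM=M^2=0$. So $|M|$ is free and composed with a fibration, whose general fiber $\Phi$ satisfies $L\Phi=0$. The map given by $|M|$ is not constant on $F$. Hence $K\Phi=-F\Phi<0$, and adjunction gives the claim.

(3) Let $p$ be a separating node. Since $p_g(S)=q=0$, the adjunction sequence gives $h^0(K+A_p)=p_a(A_p)\geq1$, and likewise for $A'_p$. The multiplication map
$$H^0(K+A_p)\otimes H^0(K+A'_p)\longrightarrow H^0(2K+F)$$
is injective on each factor. By Hopf's lemma,
$$h^0(2K+F)\geq p_a(A_p)+p_a(A'_p)-1=g-1.$$
In particular $2L-F$ is effective, so $2L^2\geq LF>0$. Now (1) applies.
\end{proof}

Suppose next that there is a fibration $\alpha:S\to\Gamma$ with rational general fiber $\Phi$. Then $g(\Gamma)=q$. Put
$$d=F\Phi,\qquad \beta=K_{S/\Gamma}F=2g-2-d(2q-2)\geq0.$$
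We have $d\geq2$, because $d=1$ would give $\chi_f=r=0$. The surface $S$ is obtained from a $\PP^1$-bundle over $\Gamma$ by $N$ blow-ups. Let $E_1,\dots,E_N$ be the total transforms of the exceptional curves, and put $m_i=FE_i$. By \eqref{FE}, applied to $E_i$ and to $\Phi-E_i$, we have $1\leq m_i\leq d-1$.

A numerical class orthogonal to $\Phi$ is a linear combination of $\Phi$ and the $E_i$. So
\begin{equation}\label{orth}
XY=-\sum_{i=1}^N(XE_i)(YE_i)\qquad\text{whenever } X\Phi=Y\Phi=0.
\end{equation}

\begin{lemma}\label{ruled}
We have $\beta=\sum_i m_i(d-m_i)/d$ and
$$\omega^2=8r-N=6(g-1)+(2d-8)(q-1)-(N-\beta).$$
If $q\geq1$ and $d\geq3$, then $\omega^2\geq6(g-1)-r$.
\end{lemma}

\begin{proof}
Since $K_{S/\Gamma}^2=-N$, formula \eqref{orth} for $X=Y=dK_{S/\Gamma}+2F$ reads $4d\beta-d^2N=-\sum(2m_i-d)^2$. This is the first identity. The second follows from $K^2=8(1-q)-N$ and
$$g-1=\frac\beta2+d(q-1),\qquad r=\frac\beta2+(d-1)(q-1).$$
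If $d\geq3$, the first identity gives $N\leq3\beta/2$. If also $q\geq1$, then
$$\omega^2-6(g-1)+r=\Bigl(\frac32\beta-N\Bigr)+(3d-9)(q-1)\geq0.\qedhere$$
\end{proof}

The next lemma refines, for these surfaces, Beauville's bound for the number of components of fibers by the Picard number \cite{Bea81}.

\begin{lemma}\label{bessel}
Assume that $\delta>0$, and put $y=N-\beta$.
\begin{enumerate}
\item[$(1)$] If $d\leq3$, then $\delta\leq N\leq d^2$.
\item[$(2)$] If $y\geq3$, then $\delta\leq N/y^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p$ be a separating node. Both of its sides have positive arithmetic genus, so neither lies in a fiber of $\alpha$. Name the sides so that $a_p=A_p\Phi$ satisfies $1\leq a_p\leq d/2$.

The divisor $A_p$ has degrees $-1$ and $1$ on the two components through $p$, and degree $0$ on all other components of fibers of $f$. If $p'\neq p$ is a separating node, then $A_{p'}$ contains both or neither of these two components. So $A_pA_{p'}=0$. Applying \eqref{orth} to the classes $A_p-\frac{a_p}dF$, we see that the vectors
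$$v_p=\Bigl(A_pE_i-\frac{a_pm_i}d\Bigr)_{1\leq i\leq N}\in\R^N$$
are orthonormal. In particular $\delta\leq N$.

Let $I=\{i: m_i\in\{1,d-1\}\}$ and $n=|I|$. For $i\in I$ put $\varepsilon_i=1$ if $m_i=1$, and $\varepsilon_i=-1$ otherwise. Then
$$\varepsilon_iv_{p,i}\in\Z-\frac{a_p}d,\qquad\text{so}\qquad |v_{p,i}|\geq\frac{a_p}d\qquad(i\in I).$$
Since $|v_p|=1$, we get $n\leq d^2$. If $d\leq3$, then $n=N$. This proves (1).

The term $m_i(d-m_i)/d$ equals $1-1/d$ for $i\in I$, and is at least $1$ for $i\notin I$. So Lemma \ref{ruled} gives $y\leq n/d$. Suppose that $y\geq3$. Then $n\geq3d$. If $\varepsilon_iv_{p,i}\neq-a_p/d$ for some $i\in I$, then
$$|v_p|^2\geq\Bigl(1-\frac{a_p}d\Bigr)^2+(n-1)\frac{a_p^2}{d^2}=1+\frac{a_p(na_p-2d)}{d^2}>1,$$
which is absurd. Let $w$ be the vector with entries $\varepsilon_i$ for $i\in I$ and $0$ elsewhere. We have shown that $v_p\cdot w=-na_p/d$ for every $p$. Bessel's inequality gives $\delta n^2/d^2\leq|w|^2=n$. Hence
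$$\delta\leq\frac{d^2}n\leq\frac n{y^2}\leq\frac N{y^2}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{ct}]
We may assume $g\geq5$, and we have $\delta>0$.

If $q=0$ or $S$ is not ruled, then $\omega^2\geq6g-7$ by Lemmas \ref{nonruled} and \ref{regular}. Since $r\leq g$, inequality \eqref{UM} gives $2g^2-61g+80\leq0$. So $g\leq29$.

Otherwise $S$ is ruled over a curve of genus $q\geq1$, and $r\leq g-1$. There are three cases.

\smallskip
\emph{Case 1: $d\leq3$.} By \eqref{U3}, Lemma \ref{ruled} and Lemma \ref{bessel}(1),
$$5r\leq2(g-1)+3N\leq2(g-1)+3d^2.$$
Since $\beta\geq0$, we have $r\geq(1-1/d)(g-1)$. Hence $g\leq25$ if $d=2$, and $g\leq21$ if $d=3$.

\smallskip
\emph{Case 2: $d\geq4$ and $y\leq2$.} Lemma \ref{ruled} gives $\omega^2\geq6g-8$. Then \eqref{UM} gives $2g^2-52g+68\leq0$. So $g\leq24$.

\smallskip
\emph{Case 3: $d\geq4$ and $y\geq3$.} Now $\omega^2\geq6(g-1)-y$ and $1\leq\delta\leq N/y^2$. In particular $y\leq\sqrt N$. By \eqref{U3}, and by convexity in $y$ on the interval $[3,\sqrt N]$,
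$$g-1\leq y+2\delta\leq y+\frac{2N}{y^2}\leq\max\Bigl\{3+\frac{2N}9,\ \sqrt N+2\Bigr\}.$$
Also $N=\beta+y\leq2g-2+N/3$, so $N\leq3(g-1)$. It follows that $g\leq10$.
\end{proof}

\section{Proof of Theorem \ref{MW}}

The use of the Milnor--Wood inequality \cite{Woo71} to bound the self-intersection of a section goes back to Morita \cite{Mo88}; see also Baykur, Korkmaz and Monden \cite{BKM13}. We need to keep track of the singular fibers and of the involution.

Let $V\to B$ be the circle bundle of real tangent directions to the fibers along $P$. Its Euler number is $P^2$. Let $B^\circ=B\setminus\Sigma$. For $t\in B^\circ$, give $F_t=f^{-1}(t)$ its hyperbolic metric. Geodesic rays identify $V_t$ with the circle at infinity of the universal cover of $F_t$, i.e., with the boundary of the group $\pi_1(F_t,P(t))$. These groups form a local system. So $V|_{B^\circ}$ is a flat bundle with holonomy in ${\rm Homeo}^+(S^1)$.

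The involution $\iota$ is an isometry of each smooth fiber, and rotates $V_t$ by the angle $\pi$. It acts on the local system of groups, so it commutes with parallel transport. Therefore $W=V/\{\pm1\}$ is a circle bundle on $B$ of Euler number $2P^2$, and it is flat over $B^\circ$.

\begin{lemma}\label{boundary}
Let $D$ be a small closed disc centered at a point of $\Sigma$. Then $V|_{\partial D}$ has a flat section which extends to a continuous section of $V|_D$.
\end{lemma}

\begin{proof}
The section $P$ meets the central fiber at a smooth point. Choose a smooth simple closed curve $\gamma$ in the central fiber, passing through this point and avoiding the nodes, as follows. If the fiber is smooth, take any essential curve. Otherwise take a curve encircling one branch of a node on the component met by $P$.

Since $f$ is a submersion near $\gamma$, we can extend $\gamma$ to a smooth family of simple closed curves $\gamma_t:\R/\Z\to F_t$, $t\in D$, with $\gamma_t(0)=P(t)$. The vanishing cycles of a semistable fibration are essential. So for $t\neq0$ the class $[\gamma_t]\in\pi_1(F_t,P(t))$ has infinite order. Its attracting fixed point at infinity defines a flat section $\xi$ of $V|_{\partial D}$.

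For $t\in\partial D$, lift $\gamma_t$ to a path $c_t:[0,\infty)\to\widetilde F_t$ starting at the base point. For $u>0$ we have $c_t(u)\neq c_t(0)$. Let $\xi_u(t)\in V_t$ be the direction of the geodesic from $c_t(0)$ to $c_t(u)$. Uniformly in $t$, this tends to $\xi(t)$ as $u\to\infty$, and to the direction of $\gamma_t'(0)$ as $u\to0$. Thus $\xi$ is homotopic to a section which is defined on all of $D$.
\end{proof}

Put $b=g(B)$ and $k=|\Sigma|$. By Lemma \ref{boundary}, $2P^2$ is the Euler number of the flat bundle $W$ on the complement of the discs, relative to flat sections on the boundary. Identify a fiber of $W$ with $\R/\Z$, and lift the holonomies of standard generators of $\pi_1(B^\circ)$ to homeomorphisms of $\R$. We obtain a relation
$$[\phi_1,\psi_1]\cdots[\phi_b,\psi_b]\,\tau_1\cdots\tau_k=\text{translation by }\pm2P^2,$$
in which each $\tau_j$ has a fixed point.

For an increasing homeomorphism $\phi$ of $\R$ commuting with integer translations, any two values of $\phi(x)-x$ differ by less than $1$. So each $\tau_j$ moves every point by less than $1$, and each commutator moves every point by less than $2$. Hence $|2P^2|<2b+k$.

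Apply this to the pull-back of $W$ to a connected unramified cover of $B^\circ$ of degree $m$. Both the relative Euler number and the Euler characteristic are multiplied by $m$. Therefore
$$m\,|2P^2|<m(2b-2+k)+2.$$
Letting $m\to\infty$, we obtain Theorem \ref{MW}.\hfill\qed

\section{Proof of Theorem \ref{main}}

\begin{lemma}\label{conic}
Let $f:S\to\PP^1$ be a non-isotrivial semistable fibration with $s\leq5$. Suppose that there is a fibration $\alpha:S\to\Gamma$ with rational fiber $\Phi$ and $F\Phi=2$. Then $g\leq3$.
\end{lemma}

\begin{proof}
Choose a set $\Sigma$ of five points outside which $f$ is smooth. We use the notation introduced before Lemma \ref{ruled}, with $d=2$. All $m_i$ equal $1$, so $L$ is orthogonal to $\Phi$ and to all $E_i$. Thus $L$ is numerically a multiple of $\Phi$. Since $LF=2g-2$, we get
$$\omega\equiv(g-1)\Phi+F.$$

The map $(\alpha,f):S\to\Gamma\times\PP^1$ has degree two. Its involution $\iota$ is biregular, by the uniqueness of the relatively minimal model. Let $Z$ be the one-dimensional part of the fixed locus. It is a smooth curve, and $\iota$ acts by $-1$ on its normal bundle. The fibers of $f$ are reduced and $f\circ\iota=f$. Hence $Z$ contains no component of a fiber of $f$, and $Z$ is transverse to all smooth fibers. Counting the fixed points of $\iota$ on general fibers of $\alpha$ and $f$, we find $Z\Phi=2$ and $ZF=\beta$. So
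\begin{equation}\label{omegaZ}
\omega Z=2g-2+\beta.
\end{equation}

Let $Z_j$ be a component of $Z$, of degree $n_j$ over $\PP^1$, and let $\Sigma_j\subset Z_j$ be the preimage of $\Sigma$. Since $Z_j\to\PP^1$ is unramified outside $\Sigma$,
$$2g(Z_j)-2+|\Sigma_j|=3n_j.$$
The minimal resolution of $S\times_{\PP^1}Z_j$ is a semistable fibration over $Z_j$, and its relative canonical class is the pull-back of $\omega$. It has a tautological section $P_j$, which is fixed by the lift of $\iota$. By adjunction, $-P_j^2=\omega Z_j$. So Theorem \ref{MW} gives $2\omega Z_j\leq3n_j$.

Summing over $j$ and using \eqref{omegaZ}, we get $4g-4\leq\beta$. But $\beta=2g+2-4q\leq2g+2$. Hence $g\leq3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $g\geq30$ and $\snc\leq5$. By Theorem \ref{ct}, $s\leq5$. So we can choose $\Sigma$ in \S2 with $\delta=0$. By Lemma \ref{conic}, $S$ has no fibration by rational curves $\Phi$ with $F\Phi=2$. We claim that
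$$\omega^2\geq6(g-1)-r.$$
This follows from Lemma \ref{nonruled} if $S$ is not ruled, from Lemma \ref{regular}(1) and (2) if $q=0$, and from Lemma \ref{ruled} otherwise. We now conclude as in \cite{CMZ}. Inequality \eqref{U5} gives
$$17(g-1)\leq16r\leq16g,$$
so $g\leq17$, a contradiction. Sharpness follows from Example \ref{ex6} below.
\end{proof}

\section{Examples}

The first example is Beauville's construction. We include it to show that every genus occurs.

\begin{example}[\cite{Bea81}]\label{ex6}
Let $E$ be an elliptic curve such that $E\to E/\{\pm1\}=\PP^1$ is branched over $\pm1,\pm2$. An isogeny $E'\to E$ of degree $g+1$ induces a map $\varphi:\PP^1\to\PP^1$ of degree $g+1$. Its branch values lie in $\{\pm1,\pm2\}$, and its ramification indices are at most $2$.

Let $R\subset\PP^1\times\PP^1$ be the union of the graphs $t=\varphi(x)$ and $t=-\varphi(x)$. They meet transversally, over $t=0$ and $t=\infty$. The class of $R$ is even. Let $S$ be the minimal resolution of the double cover branched along $R$, and let $f$ be the projection to the $t$-line.

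Each line $t={\rm const}$ meets $R$ in a divisor of degree $2g+2$ with multiplicities at most two. This divisor is reduced unless $t\in\{0,\infty,\pm1,\pm2\}$. So $f$ is semistable of genus $g$ with $s\leq6$. It is not isotrivial, because its stable fiber over $0$ is singular. For $g\geq30$, the inequality proved in \S4 gives
$$\snc=s=6.$$
\end{example}

The second example follows the idea of \cite{CMP}, which is to use covers of an elliptic curve branched over a single point.

\begin{example}
Let $E$ be any elliptic curve, and let $u_1,u_2$ be standard generators of $\pi_1(E\setminus\{0\})$. For $d\geq4$, the commutator of the permutations $(1\,2\,\cdots\,d)$ and $(1\,3)$ is $(1\,3)(2\,4)$.

Fix $d_1,d_2\geq4$. Let $\varphi_j:C_j\to E$ be the cover of degree $d_j$ on which $u_j$ acts as $(1\,3)$ and the other generator acts as $(1\,2\,\cdots\,d_j)$. It has exactly two ramification points, both simple and lying over $0$. So $g(C_j)=2$. Since $(1\,3)$ has a fixed point, the class of $u_j$ lies in the image of $H_1(C_j,\Z)$. Put
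$$f:S=C_1\times C_2\longrightarrow E,\qquad f(x_1,x_2)=\varphi_1(x_1)-\varphi_2(x_2).$$

The map $f$ has four critical points. They lie over $0$, and near each of them $f=x_1^2-x_2^2$ in suitable coordinates. In particular the fibers are reduced, so the finite part of the Stein factorization is unramified. It is trivial, because $f$ is surjective on $H_1$. The surface $S$ contains no rational curves. Thus $f$ is a semistable fibration with exactly one singular fiber, and so it is not isotrivial. Finally, $2g-2=K_SF=2(d_1+d_2)$. Hence
$$\snc=s=1,\qquad g=d_1+d_2+1,$$
and every $g\geq9$ occurs.
\end{example}

\end{document}
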